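\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cur}{\mathfrak j}
\newcommand{\ii}{\mathrm i}
\newcommand{\tn}{|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}

\title{Lattice gases with several conservation laws.\\ Fibonacci and golden mean dynamical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

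\begin{document}
\maketitle

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts that the normal modes of a one-dimensional driven system have dynamical exponents in the sequence $2,\frac32,\frac53,\frac85,\dots$ of ratios of Fibonacci numbers, or equal to the golden mean. We prove this prediction for finite-range lattice gases with product invariant measures and distinct characteristic velocities, provided that every mode with a quadratic self-coupling, if there is any, is also driven by a diffusive mode. All the Fibonacci ratios and the golden mean occur in this class. A mode with predicted exponent $z<2$ relaxes at wave number $\kappa$ in time $|\kappa|^{-z+o(1)}$, and its diffusivity grows like $t^{2-z+o(1)}$. The jump rates are fixed, and neither integrability nor attractiveness is used. The proof is a multi-scale analysis of Feshbach-Schur type in the occupation numbers of the hydrodynamic modes.
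\end{abstract}

\noindent\textbf{Summary of contents}
\begin{itemize}
\item Sections \ref{intro} and \ref{generator} contain the model, the predicted exponents, and the form of the resolvent equation in the sectors of given occupation number.
\item Section \ref{multiscale} contains the multi-scale analysis. The flow is sketched in Section \ref{outline}, the results are stated in Section \ref{results}, and the estimates are proved in Section \ref{control}.
\item In Section \ref{last} the flow is brought down to the two lowest sectors, and the exponents are read off.
\item Section \ref{appendix} is an Appendix with the microscopic computations and the examples.
\end{itemize}

\section{Introduction: driven lattice gases with several conservation laws}\label{intro}

A one-dimensional lattice gas with $n$ conserved densities has $n$ normal modes. Mode $\alpha$ travels with a velocity $v_\alpha$, and a wave of small wave number $\kappa$ in this mode is expected to die out after a time of order $|\kappa|^{-z_\alpha}$. The problem is to determine the dynamical exponents $z_\alpha$ at fixed jump rates, for $n\ge2$.

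The expected answer comes from nonlinear fluctuating hydrodynamics \cite{vB,Sp,FSS}. One expands the macroscopic flux to second order and closes the equations for the correlations by a mode-coupling approximation. For $n=2$, Spohn and Stoltz \cite{SS} and Popkov, Schmidt and Sch\"utz \cite{PSS} found in this way a class in which both exponents equal $\frac{1+\sqrt5}2$. Popkov, Schadschneider, Schmidt and Sch\"utz \cite{PSSS} then obtained the whole Fibonacci family for general $n$, and tested it numerically on multi-lane exclusion processes. See \cite{DS} for a recent account of the predictions for two modes.

The rigorous results at fixed rates cover a small part of this picture. The exponent $\frac32$ of a mode driven by a diffusive mode has been derived, with its scaling function, for harmonic chains with conservative noise \cite{BBO,JKO,BGJ}. There the equations for the correlations close exactly. A harmonic chain in a magnetic field has exponent $\frac53$ in a two-step limit \cite{SSS}, but for a different reason, namely a vanishing sound velocity. For a nonlinear chain with exponential interactions, Bernardin and Gon\c calves \cite{BG} placed the diffusivity between $t^{1/4}$ and $t^{1/2}$ in the sense of Laplace transforms. Other results concern weak asymmetry \cite{BFS,CGMO} or long jumps \cite{CCGO}. To our knowledge, neither the golden mean nor any Fibonacci ratio after $\frac32$ has been established for a short-range system with distinct characteristic velocities.

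The closest method in this field is the resolvent method. It expands the resolvent equation by polynomial degree and truncates it \cite{LY,LQSY}. In the critical dimension two, iterating the truncation determines the logarithmic corrections \cite{Y}; see \cite{M} for the recent sharp result. In dimension one it has given the bounds $t^{1/4}$ and $t^{1/2}$, which Quastel and Valk\'o \cite{QV} extended to general lattice gases with one conservation law. The class below is the multi-component version of theirs.

\medskip

There are finitely many lanes, and lane $\ell$ has a finite set of states. A configuration $\eta=(\eta_{x,\ell})$ assigns a state to each site $x\in\Z$ of each lane. For a local function $f$, $\tau_xf$ is its translate by $x$. Two configurations $\xi,\xi'$ of the window $\{0,\dots,b\}$ are \emph{equivalent} if they differ by a permutation of the entries within each lane. Each translate of the window changes from $\xi$ to an equivalent $\xi'$ at a rate $c(\xi,\xi')\ge0$. The generator is denoted by $L$.

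\begin{definition}\label{def-gas}
We call this process a \emph{lattice gas} if the following conditions hold.
\begin{enumerate}
\item (Divergence condition) There is a local function $h$ such that
\begin{equation}\label{div}
\sum_{\xi'}\big(c(\xi,\xi')-c(\xi',\xi)\big)=(\tau_1h-h)(\xi).
\end{equation}
\item (Irreducibility) In every configuration, the exchange of two neighboring entries of a lane can be realized by boundedly many moves $\xi\to\xi'$ within a bounded distance, each with $c(\xi,\xi')+c(\xi',\xi)>0$.
\end{enumerate}
\end{definition}

By (\ref{div}), every translation invariant measure that is a product over sites and lanes is invariant, and the adjoint $L^*$ has the transposed rates. We fix such a measure $\pi$ with full support, and write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\pi)$.

For each lane choose a real orthonormal basis of the mean-zero functions of $\eta_{0,\ell}$. Together they form a list $\psi_1,\dots,\psi_n$ of conserved densities. Let $\cur_\mu$ be the current of $\psi_\mu$ through the bond $(0,1)$, so that $L\psi_\mu=\tau_{-1}\cur_\mu-\cur_\mu$. Let $j(y)$ be the mean of $\cur$ in the product measure under which $\psi$ has mean $y\in\mathbb R^n$. We expand
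\begin{equation}\label{flux}
j(y)=j(0)+Jy+G(y,y)+O(|y|^3),
\end{equation}
with $G$ a symmetric bilinear map. The matrix $J$ is symmetric (see \cite{TV} or the Appendix). An orthogonal change of basis turns the $\psi_\mu$ into the \emph{normal modes} $\phi_1,\dots,\phi_n$, for which $J=\operatorname{diag}(v_1,\dots,v_n)$. The indices $\alpha,\beta,\gamma,\delta$ refer to this basis, and $G^\alpha_{\beta\gamma}$ are the components of $G$.

\begin{definition}\label{def-z}
Mode $\alpha$ is \emph{driven} by mode $\beta$ if $\beta\ne\alpha$ and $G^\alpha_{\beta\beta}\neq0$. The exponents $z_1,\dots,z_n\in[\frac32,2]$ are the solution of
\begin{equation}\label{z}
z_\alpha=\begin{cases}2&\text{if no mode drives }\alpha,\\[2pt]
\min\big\{1+1/z_\beta:\ \beta\text{ drives }\alpha\big\}&\text{otherwise.}\end{cases}
\end{equation}
We make two assumptions throughout.
\begin{enumerate}
\item[(A1)] The velocities $v_1,\dots,v_n$ are distinct.
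\item[(A2)] If $G^\alpha_{\alpha\alpha}\ne0$, then $z_\alpha=\frac32$.
\end{enumerate}
\end{definition}

\begin{remark}
The right side of (\ref{z}) is a contraction of $[\frac32,2]^n$, so the solution exists and is unique. Starting from $\alpha$, pass repeatedly to a minimizing $\beta$. If this stops, $z_\alpha$ is one of $2,\frac32,\frac53,\frac85,\dots$. Otherwise $z_\alpha=\frac{1+\sqrt5}2$. Under (A2) these are the exponents predicted in \cite{PSSS}.
\end{remark}

We prove that the $z_\alpha$ are the true dynamical exponents; see Theorems \ref{thm-relax} and \ref{thm-diff}.

\medskip

The strategy comes from Pizzo's construction of the ground state of a Bose gas \cite{Pi}. Given complementary projections $\mathscr P,\overline{\mathscr P}$, the Feshbach-Schur map replaces an operator $\mathscr K$ by
\[
\mathscr P\mathscr K\mathscr P-\mathscr P\mathscr K\overline{\mathscr P}\,\big(\overline{\mathscr P}\mathscr K\overline{\mathscr P}\big)^{-1}\,\overline{\mathscr P}\mathscr K\mathscr P .
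\]
In \cite{Pi} this map is iterated with projections defined by occupation numbers instead of energies. The interaction links only neighboring sectors. The flow starts from a trivial bound at high occupation number and runs downwards, and a sequence of real numbers controls it although there is no small parameter.

We apply this scheme to the quanta of the normal modes. Their occupation number is the degree used in \cite{LY,LQSY}. The feature that we exploit is that, for distinct velocities, consecutive sectors act on time scales separated by a power. An error inherited from a high sector therefore becomes smaller, when measured as an exponent, at each step downwards.

\section{The generator in the sectors of given occupation number}\label{generator}

A \emph{point} is a pair $a=(x,\mu)\in\Z\times\{1,\dots,n\}$, with site $x$ and label $\mu$. A tuple $\ba=(a_1,\dots,a_m)$ is \emph{admissible} if no two of its points belong to the same site and the same lane. Up to the order of the points, the products $\chi_\ba:=\prod_i\tau_{x_i}\psi_{\mu_i}$ over admissible tuples form an orthonormal basis of $L^2(\pi)$. We call $m$ the occupation number.

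Let $g$ be a real local function of mean zero, and let
\begin{equation}\label{param}
0<\lambda<e^{-1},\qquad |\kappa|\le1,\qquad |\omega|\le 2\max_\alpha|v_\alpha|\,|\kappa|,\qquad \Lambda:=\log(1/\lambda).
\end{equation}
For admissible $\ba$ define
\begin{equation}\label{kernels}
g(\ba):=\sum_xe^{\ii\kappa x}\langle\chi_\ba,\tau_xg\rangle,\qquad
u(\ba):=\int_0^\infty e^{-(\lambda+\ii\omega)t}\sum_xe^{\ii\kappa x}\langle\chi_\ba,e^{tL}\tau_xg\rangle\,dt .
\end{equation}
If $\ba$ is not admissible, put $g(\ba):=0$ and $u(\ba):=u(\ba')$. Here $\ba'$ is an admissible tuple obtained by moving each point by at most $m$ sites, according to a rule that commutes with translations and does not depend on the order of the points. Both kernels are symmetric, and a translation of $\ba$ by $x$ multiplies them by $e^{\ii\kappa x}$.

We take the Fourier transform in the sites, with the convention $u(\ba)=\int\hat u(k)e^{\ii\sum k_ix_i}dk$, and rotate each label to the normal modes. This gives symmetric functions $u_m$ and $g_m$ on
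\[
\mathcal P_m:=\Big\{p=\big((\alpha_1,k_1),\dots,(\alpha_m,k_m)\big):\ k_i\in(-\pi,\pi],\ \ \sum_ik_i=\kappa \bmod 2\pi\Big\}.
\]
The measure on $\mathcal P_m$ is normalized Haar measure in the momenta and counting measure in the modes. Sums of momenta are reduced to $(-\pi,\pi]$. We call the entries of $p$ \emph{particles}, and set
\begin{equation}\label{KOmega}
K:=\Big(\lambda+\sum_ik_i^2\Big)^{1/2},\qquad \Omega:=\sum_iv_{\alpha_i}k_i-\omega .
\end{equation}
By (\ref{param}), $|\Omega|\le C_mK$. The quantity to be estimated is
\begin{equation}\label{energy}
\cE:=\Re\int_0^\infty e^{-(\lambda+\ii\omega)t}\sum_xe^{\ii\kappa x}\langle g,e^{tL}\tau_xg\rangle\,dt=\Re\sum_{m\geq 1}\frac1{m!}\langle g_m,u_m\rangle .
\end{equation}

Two operations connect neighboring sectors. For $i<j$, the \emph{parent} $p^{ij}_\gamma\in\mathcal P_{m-1}$ is obtained from $p$ by replacing particles $i$ and $j$ with $(\gamma,k_i+k_j)$. The \emph{child} $p^{i,q}_{\beta\gamma}\in\mathcal P_{m+1}$ is obtained by replacing particle $i$ with $(\beta,q)$ and $(\gamma,k_i-q)$. Define
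\begin{align}
E_{ij}(p)&:=(k_i+k_j)\sum_\gamma G^\gamma_{\alpha_i\alpha_j}\,u_{m-1}(p^{ij}_\gamma),\label{defE}\\
F_i(p)&:=k_i\sum_{\beta,\gamma}G^{\alpha_i}_{\beta\gamma}\int_{-\pi}^\pi u_{m+1}(p^{i,q}_{\beta\gamma})\,\frac{dq}{2\pi}.\label{defF}
\end{align}
The next proposition is the selection rule on which the flow is based. Up to a remainder controlled by the Dirichlet form, $L$ changes the occupation number by at most one, and it depends on the rates only through $v$ and $G$.

\begin{proposition}\label{prop-hier}
We have $\cE\ge0$, and $\|Ku_m\|\le C_m\cE^{1/2}$ for all $m\ge1$. For $m\ge2$,
\begin{equation}\label{hier0}
\Omega u_m+2\sum_{i<j}E_{ij}+\sum_iF_i=\ii g_m+r_m,\qquad \|K^{-1}r_m\|\le C_m(\Lambda\cE)^{1/2}.
\end{equation}
For $m=1$,
\begin{equation}\label{hier1}
(\Omega+\ii\lambda)u_1+F_1=\ii g_1+r_1,\qquad |r_1|\le C|\kappa|(\Lambda\cE)^{1/2}.
\end{equation}
\end{proposition}

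\begin{proof} See the Appendix. \end{proof}

\noindent\textbf{Notation}
\begin{enumerate}
\item Constants $c,C>0$ may depend on the model, on the occupation number, and on the exponents $\theta,\vartheta$ introduced below. They never depend on $\lambda,\kappa,\omega$ or on the scale $\sigma$.
\item $X\lesssim Y$ means $X\le C\Lambda^CY$. In particular, summing over the dyadic scales between $\lambda$ and a constant costs nothing.
\item $\|\cdot\|$ is the norm of $L^2(\mathcal P_m)$, and $\|\cdot\|_\cA$ is the norm of $L^2(\cA)$ for $\cA\subset\mathcal P_m$.
\item $c_0:=\frac12\min_{\alpha\ne\beta}|v_\alpha-v_\beta|$.
\end{enumerate}

\section{Multi-scale analysis in the occupation numbers of the normal modes}\label{multiscale}

\subsection{The Feshbach-Schur operators}

\subsubsection{Informal description of the flow}\label{outline}

Nothing in this subsection or the next is used in the proofs. Replace the remainder in (\ref{hier0}) by a diffusive term, so that $L$ is block tridiagonal. Eliminating the sectors one at a time from above produces the operators
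\[
\mathscr K^{(m)}=K^2-\ii\Omega-L_{m,m+1}\big(\mathscr K^{(m+1)}\big)^{-1}L_{m+1,m},
\]
and the solution is rebuilt by $u_{m+1}=(\mathscr K^{(m+1)})^{-1}L_{m+1,m}u_m$.

Suppose that in $\mathscr K^{(m+1)}$ a particle $(\beta,q)$ is damped at rate $|q|^z$. When a particle $(\alpha,k)$ splits into two particles of mode $\beta\neq\alpha$, the frequency $\Omega$ changes by $(v_\beta-v_\alpha)k$. In $\mathscr K^{(m)}$ this gives $(\alpha,k)$ a damping of order
\[
k^2\int\frac{dq}{|k|+|q|^z}\ \approx\ |k|^{1+1/z}.
\]
Starting from $z=2$, the continued fraction of operators thus turns into the continued fraction $1+1/(1+1/(1+\cdots))$ of exponents. The relevant children live at frequency $|k|$, which exceeds the frequency $|k|^{1+1/z}$ of their parent by a power.

\subsubsection{Features of the strategy}

\begin{enumerate}
\item The term $\ii\Omega$ is essential, and it makes $\mathscr K^{(m)}$ non-selfadjoint. The monotonicity of truncations used in \cite{LQSY,Y} is therefore not available. We do not invert the operators $\mathscr K^{(m)}$. We estimate the vectors $u_m$ that they produce, so no truncation is needed.

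\item The estimates use the weights
\begin{equation}\label{weights}
w:=\lambda+\sum_i|k_i|^{z_{\alpha_i}},\qquad W:=w+|\Omega|,\qquad \cR_\sigma:=\{p\in\mathcal P_m:\ W(p)\le\sigma\}.
\end{equation}
The function $W$ is the expected size of $\mathscr K^{(m)}$. Including the distance $|\Omega|$ from resonance in the weight is familiar from dispersive equations \cite{Bo}. We aim at a bound on $W^{1/2}u_m$ and allow a loss $W^\theta$. The Dirichlet form gives $\theta=\frac12$ in every sector, and each step of the flow lowers $\theta$.

\item The damping in sector $m$ is extracted from the equation in sector $m+1$, as in proofs of hypocoercivity \cite{DMS}. For this one must separate a single $E_{ij}$ from the sum over all pairs. These off-diagonal terms are the usual obstacle in dimension one. We use that $E_{ij}$ does not depend on the relative momentum of the pair, and estimate it after a shift of this momentum.
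\end{enumerate}

\subsubsection{The results and the role of the assumptions}\label{results}

In the stationary process with law $\pi$ define
\[
S_\alpha(x,t):=\langle\phi_\alpha,e^{tL}\tau_x\phi_\alpha\rangle,\qquad \hat S_\alpha(\kappa,t):=\sum_xe^{\ii\kappa x}S_\alpha(x,t),
\]
\[
D_\alpha(t):=\frac1t\sum_x(x-v_\alpha t)^2S_\alpha(x,t).
\]
Both theorems hold for every lattice gas satisfying (A1) and (A2), and for every mode $\alpha$.

\begin{theorem}\label{thm-relax}
Fix $s>0$ and let $T=|\kappa|^{-s}$. As $\kappa\to0$,
\begin{align}
\sup_{0\le t\le T}\big|e^{-\ii v_\alpha\kappa t}\hat S_\alpha(\kappa,t)-1\big|&\longrightarrow0\qquad\text{if }s<z_\alpha,\label{before}\\
\frac1T\int_0^T|\hat S_\alpha(\kappa,t)|^2\,dt&\longrightarrow0\qquad\text{if }s>z_\alpha.\label{after}
\end{align}
\end{theorem}

\begin{theorem}\label{thm-diff}
If $z_\alpha<2$, then $D_\alpha(t)=t^{2-z_\alpha+o(1)}$ as $t\to\infty$. If $z_\alpha=2$, then $D_\alpha(t)\le t^{o(1)}$.
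\end{theorem}

\begin{enumerate}
\item Every directed graph occurs as the relation ``is driven by'' (Proposition \ref{prop-ex}). Hence every Fibonacci ratio is the dynamical exponent of some lattice gas.

\item The golden mean occurs already with nearest-neighbor jumps, in a two-lane exclusion process of the type used in \cite{PS,PSS}. Particles jump to the left at rate $1$. They jump from $x$ to $x+1$ at rate
\begin{equation}\label{golden-rates}
1+\tfrac12(\eta_{x,2}+\eta_{x+1,2})\ \text{ on lane }1,\qquad \tfrac12(1+\eta_{x,1}+\eta_{x+1,1})\ \text{ on lane }2.
\end{equation}
At the densities $(\frac12,\frac13)$ both modes have $z=\frac{1+\sqrt5}2$, and $D_\alpha(t)=t^{(3-\sqrt5)/2+o(1)}$.

\item Assumption (A1) produces the separation of time scales. Assumption (A2) ensures that a self-coupling is never stronger than the damping due to the other modes. For $n=2$ we thus obtain the exponents of four classes of \cite{SS,PSS}: two golden modes, $\frac32$-L\'evy with diffusive, modified Kardar-Parisi-Zhang (KPZ) with diffusive, and two diffusive modes.

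\item Systems containing a pure KPZ mode, that is, a self-coupled mode not driven by a diffusive one, are not covered. Nor do we identify the predicted scaling functions or the factors $t^{o(1)}$.
\end{enumerate}

\subsection{Estimates along the flow}\label{control}

In this subsection $(u_m)_{m\ge2}$ is any family of symmetric functions such that, for every $m\ge2$,
\begin{equation}\label{hier}
\Omega u_m+2\sum_{i<j}E_{ij}+\sum_iF_i=r_m,\qquad \|Ku_m\|+\|K^{-1}r_m\|\lesssim1 .
\end{equation}
Here $F_i$ is given by (\ref{defF}), and $E_{ij}$ is given by (\ref{defE}) for $m\ge3$. For $m=2$ we let $E_{12}(p)=e_{\alpha_1\alpha_2}$, where $e$ is any symmetric matrix that does not depend on the momenta.

We use two consequences of Fubini's theorem. The first concerns children. For a positive weight $M$ on $\mathcal P_{m+1}$ and sets $I(p)\subset(-\pi,\pi]$, the Schwarz inequality gives
\begin{equation}\label{split}
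\Big\|k_i\int_{I(p)}u_{m+1}(p^{i,q}_{\beta\gamma})\,dq\Big\|_\cA^2\le C\,\|Mu_{m+1}\|^2\ \sup_{p\in\cA}\ k_i^2\int_{I(p)}\frac{dq}{M(p^{i,q}_{\beta\gamma})^2}.
\end{equation}
At a child $K\ge c(|k_i|+|q|)$. So for $M=K$,
\begin{equation}\label{split0}
k_i^2\int_I\frac{dq}{K^2}\le C\min\{|I|,|k_i|\},\qquad k_i^2\int_{|q|>1}\frac{dq}{K^2}\le Ck_i^2 .
\end{equation}
In particular $\|F_i\|\lesssim1$. Then (\ref{hier}) with $m=2$ gives $|e|\lesssim1$.

The second concerns parents. Let $\ell_{ij}(\cA)$ be the supremum of the length of the set of values that $k_i$ takes in $\cA$, when $k_i+k_j$, the other momenta and all modes are fixed. The function $E_{ij}$ is constant on such a set, and $|k_i+k_j|\le K$ at the parent. Hence, for all $m\geq2$,
\begin{equation}\label{merge}
\|E_{ij}\|_\cA\lesssim\ell_{ij}(\cA)^{1/2}.
\end{equation}

The flow is formulated in terms of two statements:
\begin{align*}
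(\mathrm H_\theta):&\qquad\|W^{\frac12+\theta}u_m\|\lesssim1\quad\text{for all }m\ge2,\\
(\mathrm P_\theta):&\qquad\|w^{\frac12+\theta}u_m\|\lesssim1\quad\text{for all }m\ge2.
\end{align*}
Clearly $(\mathrm H_\theta)$ implies $(\mathrm P_\theta)$, and both become weaker as $\theta$ grows. Since $W\le CK$, statement $(\mathrm H_{1/2})$ holds. For $0<\theta\le\frac12$ put
\begin{equation}\label{thetastar}
\theta_*:=\max\Big\{\frac{2\theta}3,\ \frac\theta{1+2\theta}\Big\}.
\end{equation}

The first lemma bounds the terms coming from the sector above.

\begin{lemma}\label{lem-F}
Assume $(\mathrm H_\theta)$ and $(\mathrm P_\vartheta)$, where $0<\theta\le\frac12$ and $\theta_*\le\vartheta\le\theta$. Then for all $m\ge2$ and $\sigma\ge\lambda$,
\[
\|F_i\|_{\cR_\sigma}\lesssim\sigma^{\frac12-\vartheta}.
\]
\end{lemma}

\begin{proof}
Since $\|F_i\|\lesssim1$, we may assume that $\sigma$ is small. Write $(\alpha,k)$ for particle $i$. On $\cR_\sigma$ we have $|k|\le\sigma^{1/z_\alpha}\le\sigma^{1/2}$. Fix $\beta,\gamma$ with $G^\alpha_{\beta\gamma}\ne0$. We divide the range of $(p,q)$ into a few parts. On each part we choose $M$ so that the supremum in (\ref{split}) is at most $C\sigma^{1-2\vartheta}$.

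The part $|q|>1$ contributes $C\sigma$, by (\ref{split0}). For $|q|\le1$, with primes denoting values at the child,
\[
\Omega'=\Omega+(v_\beta-v_\gamma)q+(v_\gamma-v_\alpha)k .
\]

\emph{Case $\beta\ne\gamma$.} Let $X=\sigma^{1/(1+2\theta)}$. By (A1) the set $\{q:|\Omega'|\le X\}$ has length at most $CX$, so it contributes $CX$ by (\ref{split0}). On its complement take $M=W^{1/2+\theta}$. This gives
\[
k^2\int_{|\Omega'|>X}|\Omega'|^{-1-2\theta}dq\le C\sigma X^{-2\theta}=CX .
\]
Finally $X=\sigma^{1-2\theta/(1+2\theta)}\le\sigma^{1-2\vartheta}$.

\emph{Case $\beta=\gamma\ne\alpha$.} Where $|k|\le\sigma/c_0$, the bound (\ref{split0}) gives $C\sigma$. Elsewhere $|\Omega'|\ge c_0|k|$, and we take $M=W^{1/2+\theta}$. Since $\beta$ drives $\alpha$, we have $1+1/z_\beta\ge z_\alpha$. Thus
\[
k^2\int\frac{dq}{(|k|+|q|^{z_\beta})^{1+2\theta}}\le C|k|^{1+1/z_\beta-2\theta}\le C|k|^{z_\alpha-2\theta}\le C\sigma^{1-2\theta/z_\alpha},
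\]
and $\theta/z_\alpha\le2\theta/3\le\vartheta$.

\emph{Case $\beta=\gamma=\alpha$.} By (A2), $z_\alpha=\frac32$, so $w'\ge c(|k|+|q|)^{3/2}$. With $M=w^{1/2+\vartheta}$ we get $C|k|^{\frac32(1-2\vartheta)}\le C\sigma^{1-2\vartheta}$.
\end{proof}

The key estimate is the same bound for each single term coming from the sector below.

\begin{lemma}\label{lem-E}
Under the assumptions of Lemma \ref{lem-F}, for all $m\ge2$ and $\sigma\ge\lambda$,
\[
\|E_{ij}\|_{\cR_\sigma}\lesssim\sigma^{\frac12-\vartheta}.
\]
\end{lemma}

\begin{proof}
By (\ref{merge}) we may assume that $\sigma$ is small. Then all momenta below are small, and no reduction modulo $2\pi$ occurs. Fix the modes of all particles and write $s=k_i+k_j$.

\emph{1) Different modes.} If $\alpha_i\ne\alpha_j$, then at fixed $s$ the function $\Omega$ has nonzero slope in $k_i$. Hence $\ell_{ij}(\cR_\sigma)\le C\sigma$, and (\ref{merge}) gives the claim.

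From now on $\alpha_i=\alpha_j=\delta$. Put $Q=\sigma^{1/z_\delta}\le\sigma^{1/2}$. On $\cR_\sigma$ we have $|k_i|,|k_j|\le Q$. So the integration over $k_i$ at fixed $s$ contributes a factor $CQ^{1/2}$ to the norm.

\emph{2) Regular sets.} Let $m\ge3$. Call a subset of $\cR_\sigma$ \emph{regular} for the pair $(i,j)$ if on it $W(p^{ij}_\gamma)\ge c|s|$ for all $\gamma\ne\delta$. We show that the claimed bound holds on regular sets.

For $\gamma\ne\delta$ we have $|s|\le CQ^{1/2-\theta}W^{1/2+\theta}$ at the parent. By $(\mathrm H_\theta)$, the corresponding term of (\ref{defE}) has norm
\[
\lesssim Q^{1-\theta}\le\sigma^{\frac12-\frac\theta2}\le\sigma^{\frac12-\vartheta}.
\]
The term $\gamma=\delta$ is present only if $z_\delta=\frac32$. At the parent $K\ge|s|$ and $w\ge|s|^{3/2}$. By (\ref{hier}) and $(\mathrm P_\vartheta)$, the function $|s|^au_{m-1}$ has norm $\lesssim1$ on these parents, where $a=\min\{1,\frac34+\frac32\vartheta\}$. This term therefore has norm
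\[
\lesssim Q^{\frac32-a}\le Q^{\frac34-\frac32\vartheta}=\sigma^{\frac12-\vartheta}.
\]

Since $\Omega(p^{ij}_\gamma)=\Omega(p)+(v_\gamma-v_\delta)s$, the following subsets of $\cR_\sigma$ are regular:
\begin{enumerate}
\item[(a)] the set where $|s|>\sigma/c_0$;
\item[(b)] the set where $|k_l|^{z_{\alpha_l}}\ge c\sigma$ for some $l\notin\{i,j\}$.
\end{enumerate}
Indeed, in (a) the parent has $|\Omega|\ge c_0|s|$. In (b) it has $W\ge c\sigma$, which covers the values of $s$ not included in (a).

\emph{3) The remaining set.} Let $\cA=\cR_\sigma\cap\{|s|\le\sigma/c_0\}$ if $m\ge3$, and $\cA=\cR_\sigma$ if $m=2$. Let $\cA'$ be the image of $\cA$ under the shift
\[
(k_i,k_j)\longmapsto(k_i+3Q,\ k_j-3Q).
\]
The shift preserves the measure and $E_{ij}$, so $\|E_{ij}\|_\cA=\|E_{ij}\|_{\cA'}$. It also preserves $\Omega$, because the two particles have the same velocity. On $\cA'$ we have $2Q\le|k_i|,|k_j|\le4Q$. Therefore
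\[
\cA'\subset\cR_{C\sigma},\qquad\text{and}\qquad w\ge\sigma\ge|\Omega|\quad\text{on }\cA' .
\]
We solve (\ref{hier}) for $E_{ij}$ and bound the other terms on $\cA'$.
\begin{itemize}
\item $\|r_m\|_{\cA'}\lesssim\sigma^{1/2}$, since $K^2\le CW$.
\item $\|\Omega u_m\|_{\cA'}\lesssim\sigma^{1/2-\vartheta}$, by $(\mathrm P_\vartheta)$.
\item $\|F_l\|_{\cA'}\lesssim\sigma^{1/2-\vartheta}$ for all $l$, by Lemma \ref{lem-F}.
\item Consider a pair that shares one index with $(i,j)$, say $(i,l)$. At fixed $k_j$, the condition $|s|\le\sigma/c_0$ confines $k_i$ to an interval of length $C\sigma$. By (\ref{merge}), this term has norm $\lesssim\sigma^{1/2}$.
\item Consider a pair disjoint from $(i,j)$. If its modes differ, point 1) applies at scale $C\sigma$. If they agree, point 2) applies at scale $C\sigma$, since $|k_i|^{z_\delta}\ge\sigma$ makes $\cA'$ a regular set of type (b).
\end{itemize}
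This proves the lemma.
\end{proof}

Read from the side of the parent, Lemma \ref{lem-E} is a lower bound on the damping. The gain comes from the fact that the loss is paid at the frequency of the children.

\begin{lemma}\label{lem-P}
For $0<\theta\le\frac12$, statement $(\mathrm H_\theta)$ implies $(\mathrm P_{2\theta/3})$.
\end{lemma}

\begin{proof}
We divide $\mathcal P_m$ according to the largest term of $w$. If this term is $\lambda$, or belongs to a particle with exponent $2$, then $w\le CK^2$ and (\ref{hier}) suffices. The same is true where some momentum is bounded away from zero.

By symmetry it remains to consider the set where the largest term is $|k_1|^{z_\alpha}$, with $\alpha=\alpha_1$, $z_\alpha<2$ and $\sigma\le|k_1|<2\sigma$. Here $\sigma\ge\lambda$ runs over $O(\Lambda)$ small dyadic values. On this set
\[
w^{\frac12+\frac{2\theta}3}\le Cw^{\frac12+\frac\theta{z_\alpha}}\le C\sigma^{\frac{z_\alpha}2+\theta}.
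\]
So it is enough to show that $u_m$ has norm $\lesssim\sigma^{-z_\alpha/2-\theta}$ there. On the part where $|\Omega|\ge c_0\sigma$, statement $(\mathrm H_\theta)$ gives the better bound $\sigma^{-1/2-\theta}$. Let $\mathcal B$ be the part where $|\Omega|<c_0\sigma$.

Choose a mode $\delta$ that drives $\alpha$ and satisfies $z_\alpha=1+1/z_\delta$. Put $Q=\sigma^{1/z_\delta}$, so that $\sigma Q=\sigma^{z_\alpha}$. For $p\in\mathcal B$ and $|q|\le Q$, the child $p^{1,q}_{\delta\delta}$ lies in $\cR_{C\sigma}$. At this child
\[
E_{12}=k_1\sum_\gamma G^\gamma_{\delta\delta}\,u_m(p_\gamma),
\]
where $p_\gamma$ is $p$ with the mode of particle $1$ changed to $\gamma$. Lemma \ref{lem-E} in sector $m+1$, with $\vartheta=\theta$, gives
\[
\Big\|\sum_\gamma G^\gamma_{\delta\delta}\,u_m(p_\gamma)\Big\|_{\mathcal B}\lesssim\frac{\sigma^{1/2-\theta}}{\sigma Q^{1/2}}=\sigma^{-\frac{z_\alpha}2-\theta}.
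\]
For $\gamma\ne\alpha$ we have $|\Omega(p_\gamma)|\ge c_0\sigma$. By $(\mathrm H_\theta)$ these terms have norm $\lesssim\sigma^{-1/2-\theta}$. Since $G^\alpha_{\delta\delta}\ne0$, the required bound follows for the term $\gamma=\alpha$.
\end{proof}

\begin{theorem}\label{thm-flow}
If (\ref{hier}) holds, then for every $\theta\in(0,\frac12]$, every $m\ge2$ and every $\sigma\ge\lambda$,
\[
\|W^{\frac12+\theta}u_m\|\lesssim1,\qquad \|E_{ij}\|_{\cR_\sigma}\lesssim\sigma^{\frac12-\theta}.
\]
\end{theorem}

\begin{proof}
Assume $(\mathrm H_\theta)$. Lemma \ref{lem-P} gives $(\mathrm P_{\theta_*})$. So Lemmas \ref{lem-F} and \ref{lem-E} hold with $\vartheta=\theta_*$, and (\ref{hier}) yields
\[
\|\Omega u_m\|_{\cR_\sigma}\lesssim\sigma^{\frac12-\theta_*}.
\]
The set $\{|\Omega|\ge w,\ \sigma\le|\Omega|<2\sigma\}$ is contained in $\cR_{4\sigma}$. Hence $W^{1/2+\theta_*}u_m$ has norm $\lesssim1$ on it, and we sum over dyadic $\sigma\ge\lambda$. On $\{|\Omega|<w\}$ the same bound follows from $(\mathrm P_{\theta_*})$. This proves $(\mathrm H_{\theta_*})$.

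Now define $\theta_0=\frac12$ and $\theta_{l+1}=(\theta_l)_*$. By (\ref{thetastar}), $1/\theta_{l+1}\ge1/\theta_l+1$, so $\theta_l\le1/(l+2)$. Thus $(\mathrm H_\theta)$ is reached in finitely many steps for every $\theta>0$. The second bound is Lemma \ref{lem-E} with $\vartheta=\theta$.
\end{proof}

\begin{remark}
The bound with $\theta_{l+1}$ in sector $m$ uses the bound with $\theta_l$ in the sectors up to $m+3$. For a given precision, the flow therefore starts at a finite occupation number that does not depend on $\lambda$. This is why the growth of the constants with $m$ plays no role.
\end{remark}

\section{Determination of the dynamical exponents}\label{last}

\subsection{Last step: the sector with two particles}

Define
\[
U_{\beta\gamma}:=\int_{-\pi}^\pi u_2\big((\beta,q),(\gamma,\kappa-q)\big)\frac{dq}{2\pi},\qquad \sigma_\delta:=\lambda+|v_\delta\kappa-\omega|+|\kappa|^{z_\delta}.
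\]

\begin{corollary}\label{cor-two}
Assume (\ref{hier}), and let $\lambda$ and $\kappa$ be small. For every $\theta\in(0,\frac12]$,
\[
|e_{\delta\delta}|\lesssim\lambda^{-\theta}\sigma_\delta^{\frac12-\frac1{2z_\delta}},\qquad
|U_{\delta\delta}|\lesssim\lambda^{-\theta}\sigma_\delta^{\frac1{2z_\delta}-\frac12},\qquad
|U_{\beta\gamma}|\lesssim\lambda^{-\theta}\quad(\beta\ne\gamma).
\]
\end{corollary}

\begin{proof}
For two particles of mode $\delta$, the weight $W$ is comparable to $\sigma_\delta+|q|^{z_\delta}$. Hence $\cR_{C\sigma_\delta}$ contains the interval $|q|\le\sigma_\delta^{1/z_\delta}$, on which $E_{12}=e_{\delta\delta}$. Theorem \ref{thm-flow} gives the first bound.

By the same theorem and $W\ge\lambda$, we have $|U_{\beta\gamma}|^2\lesssim\lambda^{-2\theta}\int W^{-1}dq$. For $\beta=\gamma=\delta$ the integral is at most $C\sigma_\delta^{1/z_\delta-1}$. For $\beta\ne\gamma$ it is at most $C\Lambda$, by (A1).
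\end{proof}

\subsection{Relaxation of a normal mode: proof of Theorem \ref{thm-relax}}

The function $t\mapsto\hat S_\alpha(\kappa,t)$ is continuous and is the limit of covariance functions of stationary processes on large rings. So there is a probability measure $\varrho$, depending on $\kappa$, such that
\[
e^{-\ii v_\alpha\kappa t}\hat S_\alpha(\kappa,t)=\int e^{\ii\nu t}\varrho(d\nu).
\]
Take $g=\phi_\alpha$, $\lambda\le|\kappa|$, and $\omega=v_\alpha\kappa+\nu$ with $|\nu|\le c_0|\kappa|$. Then $g_m=0$ for $m\ge2$, and
\begin{equation}\label{u1}
u_1(\alpha)=\int\frac{\varrho(d\nu')}{\lambda+\ii(\nu-\nu')},\qquad 0<\cE=\Re u_1(\alpha)\le\frac1\lambda .
\end{equation}
By Proposition \ref{prop-hier}, the family $\cE^{-1/2}u_m$ satisfies (\ref{hier}) with
\[
e_{\beta\gamma}=\cE^{-1/2}\kappa\sum_{\alpha'}G^{\alpha'}_{\beta\gamma}u_1(\alpha').
\]
For $\delta\ne\alpha$, the scale $\sigma_\delta$ is comparable to $|\kappa|$. Also $\sigma_\alpha\ge|\kappa|^{z_\alpha}$.

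\medskip\noindent\emph{Proof of (\ref{before}).} Let $\nu=0$. We apply Corollary \ref{cor-two} to the terms of $F_1(\alpha)$. Apart from the common factor $\lambda^{-\theta}\cE^{1/2}$, a mode $\delta$ driving $\alpha$ contributes $|\kappa|^{(1+1/z_\delta)/2}$, a self-coupling contributes $|\kappa|^{3/4}$, and a pair $\beta\ne\gamma$ contributes $|\kappa|$. By (\ref{z}) and (A2), each of these is at most $|\kappa|^{z_\alpha/2}$. Now (\ref{hier1}) and (\ref{u1}) give
\begin{equation}\label{conc}
\int\frac{\nu'^2}{\lambda^2+\nu'^2}\,\varrho(d\nu')=\Re\big(1-\lambda u_1(\alpha)\big)\lesssim\lambda^{-\theta}\Big(\frac{|\kappa|^{z_\alpha}}\lambda\Big)^{1/2}.
\end{equation}
We may assume $1\le s<z_\alpha$. With $\lambda=1/T$ and $\theta$ small, the right side tends to zero like a power of $|\kappa|$. For $t\le T$ we have $|e^{\ii\nu't}-1|^2\le5\nu'^2/(\lambda^2+\nu'^2)$, and (\ref{before}) follows.

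\medskip\noindent\emph{Proof of (\ref{after}).} We claim that, uniformly in $|\nu|\le c_0|\kappa|$,
\begin{equation}\label{damp}
|u_1(\alpha)|\lesssim\lambda^{-\theta}|\kappa|^{-z_\alpha/2}\cE^{1/2}.
\end{equation}
If $z_\alpha=2$, this follows from $\|Ku_1\|\le C\cE^{1/2}$. Otherwise choose $\delta$ driving $\alpha$ with $z_\alpha=1+1/z_\delta$. The bound on $e_{\delta\delta}$ in Corollary \ref{cor-two} is (\ref{damp}) with $\sum_\gamma G^\gamma_{\delta\delta}u_1(\gamma)$ on the left. For $\gamma\ne\alpha$ we have $|\Omega|\ge c_0|\kappa|$, and $|F_1|\le C|\kappa|^{1/2}\cE^{1/2}$ by (\ref{split0}). So (\ref{hier1}) gives $|u_1(\gamma)|\lesssim|\kappa|^{-1/2}\cE^{1/2}$. This proves (\ref{damp}).

Since $\cE\le|u_1(\alpha)|$, we get $\cE\lesssim\lambda^{-2\theta}|\kappa|^{-z_\alpha}$. Writing $\cE(\nu)$ to show the dependence on $\nu$, we have
\[
\lambda\int_0^\infty e^{-\lambda t}|\hat S_\alpha(\kappa,t)|^2dt=\int\lambda\cE(\nu)\,\varrho(d\nu)\le\varrho\big(|\nu|>c_0|\kappa|\big)+C\Lambda^C\lambda^{1-2\theta}|\kappa|^{-z_\alpha}.
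\]
The first term tends to zero by (\ref{conc}) with $\lambda=|\kappa|$. The second tends to zero for $\lambda=1/T$, $s>z_\alpha$ and $\theta$ small. This proves (\ref{after}). \qed

\subsection{Growth of the diffusivity: proof of Theorem \ref{thm-diff}}

Take $\kappa=\omega=0$ and $g=\cur_\alpha-j_\alpha(0)-v_\alpha\phi_\alpha$. Then $\cE=\cE(\lambda)$ is the Laplace transform of the total current correlation. Put $a=2-z_\alpha$. We first show that
\begin{equation}\label{laplace}
1+\cE(\lambda)=\lambda^{-a+o(1)}\qquad(\lambda\to0).
\end{equation}

By (\ref{flux}), $g_1=0$ and $g_2=2G^\alpha_{\alpha_1\alpha_2}+O(K)$. Only finitely many $g_m$ are nonzero. For $m\ge3$ they are bounded and $\mathcal P_m$ has dimension at least two, so $\|K^{-1}g_m\|\lesssim1$. We absorb all of $g$ except the constant $2G^\alpha$ into the remainders. Then $(1+\cE)^{-1/2}u_m$ satisfies (\ref{hier}) with $e=-\ii(1+\cE)^{-1/2}G^\alpha$, and $\sigma_\delta=\lambda$ for all $\delta$.

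If $a>0$, choose $\delta$ driving $\alpha$ with $1-1/z_\delta=a$. The bound on $e_{\delta\delta}$ gives $\lambda^{-a+2\theta}\lesssim1+\cE$. If $a=0$ this lower bound is trivial. In the other direction, $1-1/z_\delta\le a$ whenever $G^\alpha_{\delta\delta}\ne0$. So (\ref{energy}) and the bounds on $U$ give
\[
\cE\lesssim\lambda^{-\frac a2-\theta}(1+\cE)^{1/2}.
\]
Since $\theta$ is arbitrary, (\ref{laplace}) follows.

We now pass from $\lambda$ to $t$. Let $\tn Z\tn^2:=\sum_x\operatorname{Cov}(Z,\tau_xZ)$ and $V(t):=\tn\int_0^tg(\eta(t'))\,dt'\tn^2$. The total current correlation is the Fourier transform of a finite symmetric positive measure $\varsigma$. In terms of it,
\[
V(t)=\int\frac{4\sin^2(\nu t/2)}{\nu^2}\,\varsigma(d\nu),\qquad \cE(\lambda)=\int\frac\lambda{\lambda^2+\nu^2}\,\varsigma(d\nu)=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}V(t)\,dt .
\]
Hence $\sup_{t'\le t}V(t')\le5t\,\cE(1/t)\le t^{1+a+o(1)}$.

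For the lower bound let $a>0$. By stationarity $\sqrt V$ is subadditive, so
\[
V(t')\le2(t'/t)^2V(t)+t^{1+a+o(1)}\qquad\text{for all }t'\ge0 .
\]
Integrating in $t'$ gives
\[
\cE(\lambda)\le\frac{2V(t)}{t^2\lambda}+\lambda\,t^{1+a+o(1)}.
\]
Choose $\lambda=t^{-1-\varepsilon}$ with $\varepsilon>0$. The left side is $t^{a(1+\varepsilon)+o(1)}$, and the last term is negligible in comparison. Thus $V(t)\ge t^{1+a-\varepsilon}$ for large $t$. Therefore $V(t)=t^{1+a+o(1)}$.

By Lemma \ref{lem-GK}, $\sqrt{tD_\alpha(t)}=\sqrt{V(t)}+O(\sqrt t)$. The theorem follows. \qed

\section{Appendix}\label{appendix}

We first prove Proposition \ref{prop-hier}. For one conservation law, related estimates that remove the hard core and the higher order parts of the generator appear in \cite{LQSY,QV}. We work with the labels $\mu$ and rotate to the normal modes at the end. Sums over tuples are taken modulo translations. By Plancherel's theorem, $\|Kf\|^2$ is comparable to $\lambda\|f\|^2$ plus the squared norm of the lattice gradient of $f$.

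We use the finite speed of propagation of finite-range dynamics \cite[Ch.~I]{Li}. For local $f,g$ and fixed $t$, the covariance of $f$ and $e^{tL}\tau_xg$ decays exponentially in $|x|$. This holds uniformly on rings, and the covariance on a ring converges to the one on $\Z$ as the ring grows.

\begin{lemma}\label{lem-energy}
We have $\|Ku_m\|^2\le C_m\cE$. Write $L^*\chi_\ba=\sum_Bl(\ba;B)\chi_B$, where $B$ runs over admissible sets of points. Then for admissible $\ba$,
\begin{equation}\label{exact}
(\lambda+\ii\omega)u(\ba)-\sum_Bl(\ba;B)\,u(B)=g(\ba).
\end{equation}
\end{lemma}

\begin{proof}
On a ring of $N$ sites take $\kappa_N\in2\pi\Z/N$ with $\kappa_N\to\kappa$, and solve $(\lambda+\ii\omega-L)u^N=\sum_xe^{\ii\kappa_Nx}\tau_xg$. The ring version of the sum over $x$ in (\ref{kernels}) is bounded uniformly in $N$ and $t$, by translation invariance and the Schwarz inequality. Hence $\langle\chi_\ba,u^N\rangle\to u(\ba)$. Equation (\ref{exact}) has finitely many terms, so it passes to the limit.

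By irreducibility and the Schwarz inequality along the paths of moves,
\[
N\Re\langle g,u^N\rangle=\lambda\|u^N\|^2-\Re\langle u^N,Lu^N\rangle\ge\lambda\|u^N\|^2+c\sum_{x,\ell}\|u^N\circ\iota_{x,\ell}-u^N\|^2,
\]
where $\iota_{x,\ell}$ exchanges the sites $x$ and $x+1$ in lane $\ell$. This exchange acts on the basis $\chi_\ba$ by moving the points. Divide by $N$ and use Fatou's lemma. This bounds by $C_m\cE$ both $\lambda\sum|u(\ba)|^2$ and the sum of the squared increments of $u$ under exchanges, over admissible $m$-tuples.

Two admissible tuples with the same labels and at bounded distance are connected by boundedly many exchanges. So the same bounds hold for the extended kernel and its lattice gradient.
\end{proof}

Call two points \emph{close} if their distance is at most a fixed large constant. Let $\cC$ be the set of tuples with at least two close pairs; the two pairs may share a point.

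\begin{lemma}\label{lem-trace}
(i) $\sum_{\ba\in\cC}|f(\ba)|^2\le C\Lambda\|Kf\|^2$.

(ii) Let $f^\circ$ be the restriction of $f$ to $x_i=x_j$, regarded as a function of $m-1$ sites. Then $\|K^{1/2}f^\circ\|\le C\|Kf\|$.
\end{lemma}

\begin{proof}
In Fourier variables, fixing a difference $x_i-x_j$ means integrating over $k_i$ at fixed $k_i+k_j$, against a phase. For (i) we fix two differences and apply the Schwarz inequality. The resulting two-dimensional integral of $K^{-2}$ is at most $C\Lambda$. For (ii), let $K_\circ$ be the value of $K$ after merging the two momenta. Then $K^2\ge c(K_\circ^2+k_i^2)$, so $\int K^{-2}dk_i\le C/K_\circ$.
\end{proof}

For integers $s,t\ge1$, an \emph{$(s,t)$-vertex} is a function $d(\ba;B)$ of an $s$-tuple $\ba$ and a multiset $B$ of $t$ points, both with prescribed labels. It is required to be translation invariant, to vanish unless all points lie within a bounded distance of each other, and to satisfy
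\begin{equation}\label{marg}
\sum_\ba d(\ba;B)=0\ \text{ for each }B,\qquad\sum_Bd(\ba;B)=0\ \text{ for each }\ba .
\end{equation}
Let $x$ be the site of the first point of $\ba$, and $x'$ the leftmost site of $B$. The \emph{moment} of the vertex is $d_1:=\sum(x'-x)\,d(\ba;B)$. Given a tuple $\bb$ of further points, let $f^\circ(x,\bb)$ be the value of $f(\ba,\bb)$ after all points of $\ba$ are moved to $x$. Define $u^\circ(x',\bb)$ from $u(B,\bb)$ in the same way.

\begin{lemma}\label{lem-vertex}
Let $s\in\{1,2\}$, and let $k$ be the momentum conjugate to the first variable of $f^\circ$ and $u^\circ$. Then
\[
\sum_{\ba,B,\bb}\overline{f(\ba,\bb)}\,d(\ba;B)\,u(B,\bb)=\langle f^\circ,\ii d_1k\,u^\circ\rangle+O\big(\|Kf\|\,\|Ku\|\big).
\]
If $s+t\ge4$, the whole expression is $O(\Lambda^{1/2}\|Kf\|\,\|Ku\|)$. If $s=1$, then $\|Kf\|$ may be replaced by $\|kf\|$ in both bounds.
\end{lemma}

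\begin{proof}
Write $f=f^\circ+(f-f^\circ)$ and $u=u^\circ+(u-u^\circ)$. The two differences are sums of boundedly many gradients, so their product is an error term. In the term containing $f-f^\circ$ and $u^\circ$, sum first over $B$. By (\ref{marg}) this turns $u^\circ$ into a combination of gradients. In the term containing $f^\circ$ and $u-u^\circ$, sum first over $\ba$, with the same effect on $f^\circ$.

The remaining term is a convolution in $x-x'$ with a finitely supported kernel of sum zero. Its symbol is $\ii d_1k+O(k^2)$. The part $O(k^2)$ is an error term, since $\|kf^\circ\|\le C\|Kf\|$ and $\|ku^\circ\|\le C\|Ku\|$.

If $t\ge3$, the main term is at most $C\|kf^\circ\|\,\|u^\circ\|$, and Lemma \ref{lem-trace}(i) applies to $u^\circ$. If $s=t=2$, it is at most $C\|K^{1/2}f^\circ\|\,\|K^{1/2}u^\circ\|$, and Lemma \ref{lem-trace}(ii) applies. If $s=1$, then $f=f^\circ$, and only its gradient in the first variable was used.
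\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-hier}]
The bound on $Ku_m$ is Lemma \ref{lem-energy}. It remains to rewrite (\ref{exact}).

\emph{1) The coefficients.} Put $l(\ba;\cdot)=0$ if $\ba$ is not admissible. For admissible $\ba$ we have $l(\ba;B)=\langle\chi_\ba,L\chi_B\rangle$, and in particular $l(\ba;\emptyset)=0$. On a large ring, the sum of all $\chi_B$ with given labels is invariant under every move. It is therefore annihilated by $L$ and by $L^*$. So $l$ satisfies (\ref{marg}) for any given labels. Moreover, $L^*$ obeys the Leibniz rule on a product of functions whose supports are far apart.

Let $\ba_{\ne i}$ and $\ba_{\ne i,j}$ denote $\ba$ with the indicated points removed. On all tuples define
\[
T_iu(\ba):=\sum_Bl(a_i;B)\,u(B,\ba_{\ne i}),\qquad
T_{ij}u(\ba):=\sum_Bl(a_i,a_j;B)\,u(B,\ba_{\ne i,j})-T_iu(\ba)-T_ju(\ba).
\]
By the Leibniz rule, $T_{ij}u$ vanishes unless $a_i$ and $a_j$ are close. Each of its three parts satisfies (\ref{marg}). Thus $T_i$ is a finite sum of $(1,t)$-vertices, and $T_{ij}$ is a finite sum of $(2,t)$-vertices.

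\emph{2) The equation on all tuples.} Let $\zeta=\lambda+\ii\omega$, and note that $|\zeta|\le CK$ in every sector. Let $\mathbf 1_{ij}$ indicate that $a_i$ and $a_j$ share site and lane. Define $\tilde r$ by
\begin{equation}\label{alltuples}
\zeta u-\sum_iT_iu-\sum_{i<j}T_{ij}u=g+\sum_{i<j}\mathbf 1_{ij}\Big(\zeta u-\sum_{i'\ne i,j}T_{i'}u\Big)+\tilde r .
\end{equation}
Then $\tilde r=0$ outside $\cC$. Indeed, such a tuple has at most one close pair $(i,j)$. If the tuple is admissible, (\ref{alltuples}) reduces to (\ref{exact}) by the Leibniz rule. If it is not, then $g=0$ and $(T_i+T_j+T_{ij})u=0$.

We pair the last two terms of (\ref{alltuples}) with a test function $f$, and show that the result is $O((\Lambda\cE)^{1/2}\|Kf\|)$.
\begin{itemize}
\item In $\tilde r$, substitute (\ref{exact}) for $g$ on admissible tuples. Split the sum in (\ref{exact}) by the Leibniz rule over the clusters of $\ba$, which are the connected components for the relation of being close. By (\ref{marg}), every term of $\tilde r$ is then a bounded multiple of $\zeta u$ or a combination of boundedly many gradients of $u$. Each gradient occurs for boundedly many $\ba$, because no cluster is replaced by the empty set. So $\|\tilde r\|\le C\cE^{1/2}$, and Lemma \ref{lem-trace}(i) applies to $f$.
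\item For $\mathbf 1_{ij}\zeta u$, apply Lemma \ref{lem-trace}(ii) to $f$ and to $u$.
\item For $\mathbf 1_{ij}T_{i'}u$, group the sets $B$ into classes of translates. By (\ref{marg}), each class gives a Fourier multiplier $O(|k_{i'}|)$ acting on a restriction of $u$. If $|B|=1$, apply Lemma \ref{lem-trace}(ii) to $f$ and to $u$. If $|B|\ge2$, the restriction is to a subset of $\cC$. We then move the multiplier onto $f$ and apply Lemma \ref{lem-trace}(i) to $u$.
\end{itemize}

\emph{3) The main terms.} By Lemma \ref{lem-vertex}, only the moments of the vertices of types $(1,1)$, $(1,2)$ and $(2,1)$ remain. The mean of $\chi_B$ at density $y$ is the product of the $y_\mu$ over the labels of $B$. So $\sum_B\langle\chi_B,\cur_\mu\rangle$, taken over the sets with given labels, is the coefficient of the corresponding monomial in $j_\mu(y)$.

For $a=(x,\mu)$ we have $L^*\chi_a=\tau_{x-1}\cur^*_\mu-\tau_x\cur^*_\mu$, where $\cur^*$ is the current of the transposed rates. Its mean is $-j(y)$, because equivalent configurations have equal weight. The moment of a $(1,t)$-vertex is therefore the coefficient of the corresponding monomial in $j_\mu$. Hence the main term of $T_iu$ is $\ii k_iJu_m+\ii F_i$, with $J$ acting on the label of particle $i$.

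For $B=\{(x',\mu')\}$ we use $L\chi_B=\tau_{x'-1}\cur_{\mu'}-\tau_{x'}\cur_{\mu'}$ instead. For type $(1,1)$ this computes the same moment with $J$ transposed, so $J$ is symmetric. For type $(2,1)$ the moment is $\sum_\ba\langle\chi_\ba,\cur_{\mu'}\rangle=\partial_{\mu_i}\partial_{\mu_j}j_{\mu'}(0)$. Hence the main term of $T_{ij}u$ is $2\ii E_{ij}$.

Multiply (\ref{alltuples}) by $\ii$ and rotate to the normal modes. For $m\ge2$ we absorb $\ii\lambda u_m$ into the remainder and obtain (\ref{hier0}) by duality. For $m=1$ only $T_1$ is present, and the last statement of Lemma \ref{lem-vertex} gives (\ref{hier1}).
\end{proof}

The next lemma is a form of the standard Green-Kubo relation.

\begin{lemma}\label{lem-GK}
$D_\alpha(t)\ge0$, and $\big|\sqrt{tD_\alpha(t)}-\sqrt{V(t)}\big|\le C\sqrt t$.
\end{lemma}

\begin{proof}
Drop the index $\alpha$, and write $\phi(x,t)=\tau_x\phi(\eta(t))$. Let $I_x$ be the amount of $\phi$ that crosses the bond $(x,x+1)$ up to time $t$. Then $\phi(x,t)-\phi(x,0)=I_{x-1}-I_x$. With $C(x)=\operatorname{Cov}(I_0,I_x)$ this gives
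\[
2\cdot\mathbf 1_{x=0}-S(x,t)-S(-x,t)=2C(x)-C(x-1)-C(x+1).
\]
Multiplying by $x^2$ and summing, we get $\sum_xx^2S(x,t)=\tn I_0\tn^2$. Similarly $\sum_xS(x,t)=1$, and
\[
\sum_xxS(x,t)=\sum_x\operatorname{Cov}(I_x,\phi(0,0))=t\sum_x\langle\cur,\tau_x\phi\rangle=vt .
\]
Hence $tD(t)=\tn I_0-vt\,\phi(0,0)\tn^2$.

Now $I_0=\int_0^t\cur(\eta(t'))\,dt'+M$, where $M$ is a martingale. Distant translates of $M$ are orthogonal, so $\tn M\tn^2\le Ct$. Constants and the gradients $\phi(0,t')-\phi(0,0)$ have zero seminorm. The claim follows from the triangle inequality.
\end{proof}

Finally we verify the examples of Section \ref{results}.

\begin{proposition}\label{prop-ex}
(i) For every $\Gamma\subset\{1,\dots,n\}^2$ there is a lattice gas satisfying (A1) such that $G^\alpha_{\beta\beta}\ne0$ exactly when $(\alpha,\beta)\in\Gamma$.

(ii) The rates (\ref{golden-rates}) define a lattice gas. At the densities $(\frac12,\frac13)$ it satisfies (A1), it has no self-coupling, and each mode drives the other.
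\end{proposition}

\begin{proof}
Let all lanes have states $\{0,1\}$ and densities $\rho_\ell$. Let $-\Psi(\rho)$ be the mean of the function $h$ in (\ref{div}). The particle flux in lane $\ell$ is the mean rate at which the moves in one window change $X=\sum_xx\,\eta_{x,\ell}$. Exchanging $\xi$ and $\xi'$ in the gain term shows that this flux equals
\begin{equation}\label{potential}
-\operatorname{Cov}(\tau_1h-h,X)=-\sum_x\operatorname{Cov}(h,\eta_{x,\ell})=\rho_\ell(1-\rho_\ell)\,\partial_\ell\Psi(\rho).
\end{equation}

(i) Every polynomial $\Psi$ occurs. To see this, choose $h$ with mean $-\Psi$, depending on the sites $0,\dots,b-1$. Put $H=\tau_1h-h$ and
\[
c(\xi,\xi')=C+\frac{H(\xi)-H(\xi')}{2\,\#[\xi]},
\]
where $[\xi]$ is the equivalence class of $\xi$. For large $C$ all these rates are positive. Since $H$ has average zero on each class, (\ref{div}) holds. Now put $s_\ell=\rho_\ell-\frac12$ and take
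\[
\Psi=\sum_\ell\ell\,s_\ell^2+\sum_{(\ell,\ell')\in\Gamma}s_\ell\,s_{\ell'}^2 .
\]
By (\ref{potential}), at $s=0$ the lanes are the normal modes and $v_\ell=\ell/2$. The flux of lane $\ell$ contains the monomial $s_{\ell'}^2$ exactly when $(\ell,\ell')\in\Gamma$. For example, $\Gamma=\{(\ell+1,\ell):1\le\ell<n\}$ gives the exponents $2,\frac32,\frac53,\frac85,\dots$ in this order.

(ii) Irreducibility is clear, and (\ref{div}) holds with $h=-(\eta_{0,1}-\frac12)\eta_{0,2}$. Thus $\Psi=(\rho_1-\frac12)\rho_2$. In the normalized variables $y_1=2(\rho_1-\frac12)$ and $y_2=\frac3{\sqrt2}(\rho_2-\frac13)$, formula (\ref{potential}) becomes
\[
j(y)=j(0)+\tfrac{\sqrt2}6\,(y_2,\ y_1)+\tfrac16\,(-y_1^2,\ y_1y_2)+O(|y|^3).
\]
The eigenvectors of $J$ are $\mathbf e_\pm=(1,\pm1)/\sqrt2$, with velocities $\pm\sqrt2/6$. They satisfy $G(\mathbf e_\pm,\mathbf e_\pm)=-\frac{\sqrt2}{12}\,\mathbf e_\mp$, which proves the claim.
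\end{proof}

\end{document}
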